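\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
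\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Weil classes on Jacobians of Galois coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of a complex curve on which an arbitrary finite group $G$ acts. We show that algebraic correspondences identify the determinant of each isotypic part of $H^1(J)$ with a Fermat motive which depends only on the ramification. In particular, the Weil classes defined by $\QQ[G]$ are algebraic for every \'etale Galois covering, as Schoen proved for cyclic groups. We deduce the Hodge conjecture for all powers of $J$ when the curve is a very general \'etale $G$-covering of a curve of large genus.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are complex. Curves are smooth, projective and connected unless we say otherwise. Let $A$ be an abelian variety and $K\subset\End(A)\otimes\QQ$ a number field. Put $d:=\dim_K H^1(A,\QQ)$. Each embedding $\sigma:K\to\CC$ determines an eigenspace $H^1(A)_\sigma\subset H^1(A,\CC)$ of dimension $d$, and the subspace
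\[
\bigoplus_{\sigma}\ \bigwedge\nolimits^{d}H^1(A)_\sigma\ \subset\ H^d(A,\CC)
\]
is defined over $\QQ$. Its rational elements are the \emph{Weil classes} of $(A,K)$. Two facts explain the interest in them (see \cite{Weil,MZ}):
\begin{enumerate}
\item They are Hodge classes if and only if every $H^1(A)_\sigma$ has Hodge numbers $(d/2,d/2)$.
\item Even then, they need not be polynomials in divisor classes.
\end{enumerate}
Their algebraicity is a basic open case of the Hodge conjecture. For $K$ imaginary quadratic, Markman \cite{Markman} proved it for fourfolds and for sixfolds of split type. In arbitrary dimension the main construction is due to Schoen \cite{Schoen}. It applies to Prym varieties of cyclic coverings of curves, with $K$ cyclotomic, under a condition on the ramification which holds in the \'etale case. Van Geemen and Verra \cite{vGV} used it for coverings with quaternion group, and Patel and Zhang \cite{PZ} extended it to abelian \'etale coverings. The purpose of this paper is to treat all finite groups.

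In \S\ref{sec:prelim} we recall the pro-algebraic group $\bM$ which acts on the cohomology of abelian varieties and whose invariants are the algebraic classes. In \S\ref{sec:funct} we consider a local system $\cV$ with finite monodromy on a dense open subset of a curve $C$, and we attach two invariants to it. The first one is the character $\delta(\cV)$ by which $\bM$ acts on the determinant of $H^1(C,\cV)$. To define the second one, let $\DD$ be the abelian group generated by symbols $[a]$, for $a\in\QQ/\ZZ$, with the single relation $[0]=0$. We put
\[
\alpha(\cV):=\sum_{c\in C}\ \sum_{a}\,[a],
\]
where $e^{2\pi i a}$ runs, with multiplicities, through the eigenvalues of the local monodromy of $\cV$ at $c$. This element lies in the kernel $\DD^0$ of the map $\DD\to\QQ/\ZZ$, $[a]\mapsto a$. An element of $\DD$ is called \emph{symmetric} if it is invariant under $[a]\mapsto[-a]$. We write $F_N$ for the Fermat curve of degree $N$. The main result, proved in \S\ref{sec:formula}, is the following.

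\begin{theorem}\label{thm:det}
There is a unique homomorphism $j$ from $\DD^0$ to the group of characters of $\bM$ such that
\[
\delta(\cV)=j\big(\alpha(\cV)\big)
\]
for every curve and every local system $\cV$ with finite monodromy. It has the following properties:
\begin{enumerate}
\item If $\alpha\in\DD^0$ is symmetric, then $j(\alpha)=1$.
\item If $\alpha\in\DD^0$ involves only symbols $[a]$ with $Na=0$, then $j(\alpha)$ is a product of characters of $\bM$ occurring in $H^1(F_N,\CC)$.
\end{enumerate}
\end{theorem}

Formulas of this shape are known for realizations. They are the product formula of Deligne and Laumon for Frobenius determinants \cite{Deligne,Laumon}, and its counterpart for periods \cite{ST}. Our reduction to rank one by Brauer induction is borrowed from \cite{Deligne}. The new content of Theorem \ref{thm:det} is that the identity is induced by algebraic cycles.

Now let $X\to C=X/G$ be a Galois covering and let $J$ be the Jacobian of $X$. We denote by $N$ the least common multiple of the ramification indices. We say that the \emph{branching is symmetric} if the conjugacy classes of the local monodromies, counted with multiplicities, are permuted by $g\mapsto g^{-1}$. This holds if the covering is \'etale, if $N=2$, or if every element of $G$ is conjugate to its inverse. Let $K\subset\QQ[G]$ be a $\QQ$-subalgebra which is a field, with its own unit $e$. Then $K$ acts up to isogeny on the abelian subvariety $A\subset J$ which is the image of a multiple of $e$.

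\begin{theorem}\label{thm:weil}
Let $G$ be any finite group. The Weil classes of $(A,K)$ are algebraic in each of the following cases:
\begin{enumerate}
\item the branching is symmetric, for instance the covering is \'etale;
\item the branching is arbitrary and $K$ lies in a simple factor of $\QQ[G]$ with totally real centre;
\item the Weil classes are Hodge classes and the Hodge conjecture holds for all powers of $F_N$.
\end{enumerate}
\end{theorem}

No genericity is assumed here. The hypothesis on $F_N$ in (3) is known when $N$ is a prime \cite{Shioda} or a prime power \cite{Aoki2}. We do not prove it for general $N$.

In \S\ref{sec:hodge} we turn to the whole Hodge ring. Let $\bL$ be the centralizer of $G$ in $\Sp(H^1(X,\CC))$. It is a product of symplectic, orthogonal and general linear groups. Let $\bS\subset\bL$ be the subgroup where each factor has determinant $1$.

\begin{theorem}\label{thm:hodge}
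Suppose that the complexified Hodge group of $J$ contains $\bS$. Suppose also that the branching is symmetric, or that the Hodge conjecture holds for all powers of $F_N$. Then the Hodge conjecture holds for all powers of $J$ and of $X$.
\end{theorem}

The first hypothesis is supplied by a monodromy theorem of Landesman, Litt and Sawin \cite{LLS}.

\begin{corollary}\label{cor:general}
Let $G$ be any finite group and $r$ the largest dimension of its irreducible complex representations. Let $X\to C$ be a $G$-covering which is very general among those of its topological type. The Hodge conjecture holds for all powers of $J$ and of $X$ in the following cases:
\begin{enumerate}
\item the covering is \'etale and $g(C)\geq 2r+2$;
\item $g(C)>\max(2r+1,r^2)$, and the branching is symmetric or $N$ is a prime power.
\end{enumerate}
\end{corollary}

For many groups, including all groups of odd order, we also get Grothendieck's form of the conjecture.

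\begin{theorem}\label{thm:ghc}
Suppose that the complexified Hodge group of $J$ contains $\bS$, that the branching is symmetric, and that no irreducible representation of $G$ is symplectic. Then the general Hodge conjecture holds for all powers of $J$.
\end{theorem}

The paper ends with two examples and some questions which remain open.

\section{Preliminaries}\label{sec:prelim}

From now on cohomology has complex coefficients. A class is called \emph{algebraic} (resp. \emph{Hodge}) if it is a $\CC$-linear combination of classes of cycles (resp. of rational Hodge classes). For rational classes these are the usual notions.

Homological and numerical equivalence agree on abelian varieties \cite{Lieberman}, and their K\"unneth projectors are algebraic. By \cite{Jannsen}, the homological motives generated by abelian varieties therefore form a semisimple category, which is Tannakian after the usual change of signs (see \cite[Chapter 6]{AndreBook}). This category contains the motives of all products of curves. We denote by $\bM$ the kernel of the Tate character in its Tannakian group for the Betti realization, with scalars extended to $\CC$. We denote by $\bH\subset\bM$ the subgroup fixing all Hodge classes. Their images in $\GL(H^1(A))$ are reductive groups $\Hg(A)\subset\Mot(A)$, the first being the complexified Hodge group of $A$.

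We will use the following consequences of Tannakian duality. Here $Y$ is a product of curves and abelian varieties.
\begin{enumerate}
\item[(a)] The action of $\bM$ on $H^*(Y)$ is compatible with cup products, with the K\"unneth formula and with algebraic correspondences.
\item[(b)] A class in $H^*(Y)$ is algebraic (resp. Hodge) if and only if it is fixed by $\bM$ (resp. by $\bH$).
\item[(c)] The Hodge conjecture holds for all powers of $A$ if and only if $\Hg(A)=\Mot(A)$. If $A$ is the Jacobian of a curve, this is also equivalent to the Hodge conjecture for all powers of the curve.
\end{enumerate}
Properties (a) and (b) give the criterion on which the paper rests.

\begin{lemma}\label{lem:criterion}
Let $W\subset H^1(A)$ be an $\bM$-stable subspace of dimension $d$. The line $\bigwedge^dW\subset H^d(A)$ is algebraic (resp. Hodge) if and only if the character $\det W$ is trivial on $\bM$ (resp. on $\bH$).
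\end{lemma}

Since characters form a group, we may cancel a factor from a determinant. Such a cancellation for Weil classes, combined with specialization, already appears in \cite{SchoenAdd}. We will need specialization in the following standard form.

\begin{lemma}\label{lem:specialization}
Let $\mathcal{A}\to B$ be an abelian scheme over a smooth quasi-projective curve, and let $(w_t)$ be a flat family of cohomology classes over a disc centred at $0\in B$. If $w_t$ is algebraic for all $t\neq0$, then $w_0$ is algebraic.
\end{lemma}

\begin{proof}
The relative Hilbert scheme has countably many irreducible components, each proper over $B$. Choose $t\neq0$ in the disc outside the images of those which do not dominate $B$. Every subvariety of $\mathcal{A}_t$ then belongs to a flat family over a finite covering of $B$. Hence the parallel transport of its class to $0$ is algebraic. We apply this to the subvarieties occurring in an expression of $w_t$.
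\end{proof}

\section{Functoriality of the determinant $\delta(\cV)$}\label{sec:funct}

\subsection{Notations}

A \emph{finite local system} on a curve $C$ is a complex local system with finite monodromy on a dense Zariski open subset, extended to $C$ by direct image. It can be written as $\cV=(\pi_*\CC\otimes V)^G$, where $\pi:X\to C$ is a Galois covering with group $G$ and $V$ is a representation of $G$. Then
\[
H^1(C,\cV)=\big(H^1(X)\otimes V\big)^G .
\]
The group $\bM$ acts on this space through $H^1(X)$. The action does not depend on $X$, because pull-backs by coverings commute with $\bM$. We put $\delta(\cV):=\det H^1(C,\cV)$, viewed as a character of $\bM$.

The \emph{exponents} of $\cV$ at $c\in C$ are the elements $a\in\QQ/\ZZ$ such that $e^{2\pi ia}$ is an eigenvalue of the monodromy along a small positive loop around $c$. We say that $\cV$ is \emph{ramified} at $c$ if one of them is nonzero. The sum of these loops is zero in homology. Applying this to $\det\cV$, we see that $\alpha(\cV)\in\DD^0$. Conversely, every element of $\DD^0$ with nonnegative coefficients is of the form $\alpha(\cL)$ for a finite local system $\cL$ of rank one on $\PP^1$.

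If $\cL$ is nontrivial, of rank one, and ramified at $s$ points, then its Euler characteristic gives
\begin{equation}\label{eq:dim}
\dim H^1(C,\cL)=2g(C)-2+s .
\end{equation}
Finally, for $m\geq1$ and $a\in\QQ/\ZZ$ we put
\[
\partial_m(a):=\Big(\sum_{mb=a}[b]\Big)-[a]\ \in\DD .
\]
Note that $\partial_1(a)=0$ and that $\partial_m(0)$ is symmetric.

\subsection{Sums, duals and direct images}

\begin{proposition}\label{prop:funct}
Let $\cV,\cV'$ be finite local systems on $C$. Let $f:C'\to C$ be a finite morphism and $\cL$ a finite local system of rank one on $C'$. For $c\in C'$, denote by $m_c$ the ramification index of $f$ and by $a_c$ the exponent of $\cL$. Then
\begin{enumerate}
\item $\delta(\cV\oplus\cV')=\delta(\cV)\delta(\cV')$ and $\alpha(\cV\oplus\cV')=\alpha(\cV)+\alpha(\cV')$;
\item $\delta(\cV^\vee)=\delta(\cV)^{-1}$;
\item $\delta(f_*\cL)=\delta(\cL)$;
\item $\alpha(f_*\cL)=\alpha(\cL)+\sum_{c\in C'}\partial_{m_c}(a_c)$.
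\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (1) is immediate. The intersection form on $H^1(X)$ is invariant under both $G$ and $\bM$. It induces a perfect $\bM$-invariant pairing between $H^1(C,\cV)$ and $H^1(C,\cV^\vee)$, which gives (2).

For (3), choose a Galois covering $X\to C$ with group $G$ which factors through $C'=X/H$ and trivializes $\cL$. Then $\cL$ corresponds to a character $\chi$ of $H$, and $f_*\cL$ corresponds to $\Ind_H^G\chi$. The isomorphism
\[
\big(H^1(X)\otimes\Ind_H^G\chi\big)^G\simeq\big(H^1(X)\otimes\chi\big)^H
\]
of Frobenius reciprocity is natural in the $G$-module $H^1(X)$. It therefore commutes with $\bM$.

Over a small punctured disc in $C$, the local system $f_*\cL$ is a direct sum indexed by the points $c$ above the centre. On the summand indexed by $c$, the monodromy has characteristic polynomial $T^{m_c}-e^{2\pi ia_c}$. This proves (4).
\end{proof}

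\subsection{The special case of cyclic \'etale coverings}

The next result and the cycle used in its proof are due to Schoen \cite{Schoen}. We give the argument because all our other cycles are derived from this one.

\begin{proposition}\label{prop:schoen}
If $\cL$ is an unramified finite local system of rank one, then $\delta(\cL)=1$.
\end{proposition}

\begin{proof}
If $\cL$ is trivial, then $\bM$ preserves a symplectic form on $H^1(C,\cL)$ and we are done. Otherwise, by \eqref{eq:dim}, we may assume that $C$ has genus $g\geq2$. Put $d:=2g-2$. There are a cyclic \'etale covering $X\to C$, with group $G$ of order $n>1$, and a faithful character $\chi$ of $G$ such that $H^1(C,\cL)$ is the eigenspace
\[
W:=\{w\in H^1(X)\mid h^*w=\chi(h)w\ \text{ for all }h\in G\}.
\]
This space has dimension $d$.

Let $G_0$ be the kernel of the product map $G^d\to G$, and put $Y:=X^d/(G_0\rtimes\mathfrak{S}_d)$. The group $G=G^d/G_0$ acts on $Y$, with quotient the symmetric power $C^{(d)}$. This action is free. Indeed, if $(h_1,\ldots,h_d)\tau\in G^d\rtimes\mathfrak{S}_d$ fixes a point of $X^d$, then the product of the $h_i$ along each cycle of $\tau$ fixes a point of $X$ and is therefore trivial. Thus $Y\to C^{(d)}$ is \'etale.

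The canonical system $P\simeq\PP^{g-1}\subset C^{(d)}$ is simply connected. Its preimage in $Y$ is the disjoint union of $n$ copies $hP_0$, for $h\in G$. At the divisor of a form $\omega$, the differential of the Abel--Jacobi map has kernel the tangent space of $P$ and image the hyperplane $\omega^\perp\subset H^1(C,\cO_C)$. So the normal bundle $\mathcal{N}$ of $P$ fits into an exact sequence
\[
0\longrightarrow\mathcal{N}\longrightarrow H^1(C,\cO_C)\otimes\cO_P\longrightarrow\cO_P(1)\longrightarrow0,
\]
and $P_0\cdot P_0=\deg c_{g-1}(\mathcal{N})=(-1)^{g-1}$. Consider the algebraic class
\[
z:=\sum_{h\in G}\chi(h)\,[hP_0]\ \in H^d(Y).
\]
It satisfies $h^*z=\chi(h)z$. It is nonzero, because $z\cdot\overline{z}=(-1)^{g-1}n$.

The character $\chi$ does not occur in $H^0(X)$ or $H^2(X)$. Hence the pull-back of $z$ to $X^d$ is a nonzero $\mathfrak{S}_d$-invariant element of $W^{\otimes d}\subset H^d(X^d)$. As $W$ sits in odd degree, the invariant elements are the alternating tensors, which form the line $\bigwedge^dW$. This line is thus algebraic, and $\bM$ acts trivially on it.
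\end{proof}

\section{The determinant formula}\label{sec:formula}

\subsection{Key-theorem}

We first treat local systems of rank one with arbitrary ramification. We glue them along their ramification points and deform the result to an unramified local system.

\begin{theorem}\label{thm:key}
Let $\cL_1,\ldots,\cL_k$ be finite local systems of rank one on curves $C_1,\ldots,C_k$. If $\sum_i\alpha(\cL_i)$ is symmetric, then $\prod_i\delta(\cL_i)=1$.
\end{theorem}

For $k=1$ this is the ramified case of Schoen's theorem \cite{Schoen}.

\begin{proof}
The proof has three steps.

\paragraph{Step 1}
If $\cL_i$ is unramified, then $\delta(\cL_i)=1$ by Proposition \ref{prop:schoen}. If $C_i=\PP^1$ and $\cL_i$ is ramified at exactly two points, then $\delta(\cL_i)=1$ by \eqref{eq:dim}. In both cases $\alpha(\cL_i)$ is symmetric, so we may discard these indices. A local system of rank one cannot be ramified at exactly one point. Hence each remaining $C_i$, marked by the ramification points of $\cL_i$, is a stable pointed curve.

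By symmetry, the exponents $a$ and $-a$ occur equally often. The sum of all the exponents is zero, so the exponent $1/2$ occurs an even number of times. We can therefore divide the ramification points into pairs of distinct points with opposite exponents. Identifying the two points of each pair gives a nodal curve $C_0$. It suffices to treat each connected component separately. So we assume that $C_0$ is connected, and it is then stable.

\paragraph{Step 2}
Choose $n$ such that all the $\cL_i$ have monodromy in $G:=\mu_n$. Let $X_i\to C_i$ be the associated $G$-coverings, which may be disconnected. There is a faithful character $\chi$ of $G$, independent of $i$, such that $H^1(C_i,\cL_i)$ is the eigenspace $H^1(X_i)_\chi$.

Let $c,c'$ be a pair as in Step 1. Since the exponents are opposite and nonzero, the points above $c$ and above $c'$ have the same nontrivial stabilizer. It acts by inverse characters on the tangent lines above $c$ and above $c'$. We glue the two fibres by a $G$-equivariant bijection, and we do this for all pairs. We obtain a nodal curve $X_0$ with $X_0/G=C_0$. The action of $G$ is free on the smooth locus. At a node it preserves each branch and acts on the two branches by inverse characters. In other words, $X_0\to C_0$ is a balanced admissible $G$-covering without marked points.

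The stack of such coverings is smooth, and the coverings of smooth curves are dense in it \cite[\S\S 3--4]{ACV}. Hence there are a smooth quasi-projective curve $B$, a point $0\in B$, and a family of curves over $B$ with an action of $G$, such that the fibre at $0$ is $X_0$ and each fibre $X_t$ with $t\neq0$ is smooth with a free action.

\paragraph{Step 3}
Let $\varepsilon\in\QQ[G]$ be the sum of the idempotents of the faithful characters. For $t\neq0$, let $A_t\subset\Pic^0(X_t)$ be the image of $n\varepsilon$. The family $\Pic^0(X_t)$ is a semi-abelian scheme over $B$, with special fibre
\[
0\longrightarrow T\longrightarrow\Pic^0(X_0)\longrightarrow\prod_i\Pic^0(X_i)\longrightarrow0 .
\]
The character group of the torus $T$ is the first homology group of the dual graph of $X_0$. After we orient the dual graph of $C_0$, it embeds in the permutation module on the nodes of $X_0$. Every node has a nontrivial stabilizer, so no faithful character of $G$ occurs in this module. Thus $n\varepsilon$ annihilates $T$.

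It follows that the family $A_t$ has good reduction at $0$. It extends to an abelian scheme over $B$, and its fibre $A_0$ is $G$-equivariantly isogenous to the image of $n\varepsilon$ in $\prod_i\Pic^0(X_i)$. In particular, there is an $\bM$-equivariant isomorphism
\begin{equation}\label{eq:special}
H^1(A_0)_\chi\simeq\bigoplus_iH^1(C_i,\cL_i).
\end{equation}

\paragraph{Conclusion}
For $t\neq0$, the space $H^1(A_t)_\chi\simeq H^1(X_t)_\chi$ is the cohomology of an unramified local system of rank one on $X_t/G$. Its top exterior power is algebraic on $A_t$, by Proposition \ref{prop:schoen} and Lemma \ref{lem:criterion}. Lemma \ref{lem:specialization} gives the same conclusion for $t=0$. Hence $\bM$ acts trivially on the determinant of \eqref{eq:special}.
\end{proof}

\begin{corollary}\label{cor:rankone}
There is a unique homomorphism $j$ on $\DD^0$ such that $\delta(\cL)=j(\alpha(\cL))$ for all finite local systems $\cL$ of rank one. It has properties \textup{(1)} and \textup{(2)} of Theorem \ref{thm:det}.
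\end{corollary}

\begin{proof}
Every element of $\DD^0$ is a difference of two elements of $\DD^0$ with nonnegative coefficients. So the $\alpha(\cL)$ generate $\DD^0$, which gives uniqueness. For existence, suppose that $\sum_i\alpha(\cL_i)=\sum_l\alpha(\cL'_l)$. Then Theorem \ref{thm:key} applies to the family formed by the $\cL_i$ and the duals of the $\cL'_l$. By Proposition \ref{prop:funct} (2) it gives $\prod_i\delta(\cL_i)=\prod_l\delta(\cL'_l)$. Hence $j$ is well defined.

A symmetric element of $\DD^0$ acquires nonnegative coefficients after we add elements $[a]+[-a]$ to it. So property (1) also follows from Theorem \ref{thm:key}.

For property (2), consider the elements $[a]+[b]+[c]$ with $a+b+c=0$ and $Na=Nb=Nc=0$. Modulo them we have $[-a]=-[a]$ and $[a]+[b]=[a+b]$. Hence they generate the subgroup of $\DD^0$ in question. Each of them equals $\alpha(\cL)$ for a local system $\cL$ on $\PP^1\setminus\{0,1,\infty\}$ which is trivialized by the standard covering $F_N\to\PP^1$. By \eqref{eq:dim}, the space $H^1(\PP^1,\cL)$ is zero or a line in $H^1(F_N)$. The same holds for $\cL^\vee$, which accounts for the inverse character.
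\end{proof}

The next lemma is the analogue of the multiplication formula for Gauss sums. On Fermat hypersurfaces, cycles expressing this relation were found by Aoki \cite{Aoki1}.

\begin{lemma}\label{lem:mult}
For all $m\geq1$ and $a\in\QQ/\ZZ$, the element $\partial_m(a)+\partial_m(0)$ lies in $\DD^0$ and in the kernel of $j$.
\end{lemma}

\begin{proof}
Choose $b$ with $mb=a$. For $t\in\frac1m\ZZ/\ZZ$, let $\cL_t$ be the local system of rank one on $\PP^1\setminus\{0,1,\infty\}$ with exponents $b+t$, $-b$, $-t$ at $0$, $1$, $\infty$. Let $f:\PP^1\to\PP^1$ be the map $x\mapsto x^m$. The projection formula gives $f_*f^*\cL_0\simeq\bigoplus_t\cL_t$. By Proposition \ref{prop:funct} we get $\delta(f^*\cL_0)=\prod_t\delta(\cL_t)$. All these local systems have rank one, and $\alpha(f^*\cL_0)=[a]+m[-b]$. So $j$ is trivial on
\[
\sum_t\alpha(\cL_t)-\alpha(f^*\cL_0)=\sum_t[b+t]-[a]+\sum_t[-t]=\partial_m(a)+\partial_m(0).\qedhere
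\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
By Corollary \ref{cor:rankone}, it remains to prove that $\delta(\cV)=j(\alpha(\cV))$ in arbitrary rank. Let $\cV$ correspond to a representation $V$ of the group $G$ of a Galois covering $X\to C$. By Proposition \ref{prop:funct} (1), both sides of the formula extend to homomorphisms on the Grothendieck group of representations of $G$. By Brauer's theorem \cite[\S 10.5]{Serre}, this group is generated by the representations $\Ind_H^G\chi$, where $H$ is a subgroup and $\chi$ has dimension one. We may thus assume that $\cV=f_*\cL$, where $f:X/H\to C$ is the natural map and $\cL$ has rank one.

We apply Proposition \ref{prop:funct} (4) to $\cL$ and to the constant sheaf $\CC$ on $X/H$. This gives
\[
\alpha(f_*\cL)+\alpha(f_*\CC)-\alpha(\cL)=\sum_{c\in X/H}\big(\partial_{m_c}(a_c)+\partial_{m_c}(0)\big).
\]
The right-hand side lies in the kernel of $j$ by Lemma \ref{lem:mult}. So does the symmetric element $\alpha(f_*\CC)=\sum_c\partial_{m_c}(0)$. Therefore
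\[
j\big(\alpha(f_*\cL)\big)=j\big(\alpha(\cL)\big)=\delta(\cL)=\delta(f_*\cL),
\]
where the last equality is Proposition \ref{prop:funct} (3).
\end{proof}

\subsection{Interpretation in terms of Weil classes}

We fix a Galois covering $X\to C$ with group $G$, and $N$ is as in the introduction. For a virtual representation $V$ of $G$, we write $\delta(V)$ and $\alpha(V)$ for the invariants of the associated virtual local system.

\begin{proposition}\label{prop:trivial}
We have $\delta(V)=1$ in each of the following cases:
\begin{enumerate}
\item the branching is symmetric;
\item the character of $V$ is real;
\item $\delta(V)$ is trivial on $\bH$ and the Hodge conjecture holds for all powers of $F_N$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the first two cases $\alpha(V)$ is symmetric, and Theorem \ref{thm:det} (1) applies. In the third case we use that all the exponents are killed by $N$. By Theorem \ref{thm:det} (2), the character $\delta(V)$ factors through the quotient $\Mot(J(F_N))$ of $\bM$. By property (c) of \S\ref{sec:prelim}, the group $\bH$ surjects onto this quotient. Since $\delta(V)$ is trivial on $\bH$, it is trivial.
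\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weil}]
Let $e_\sigma\in K\otimes\CC\subset\CC[G]$ be the idempotent attached to an embedding $\sigma$, and put $V_\sigma:=\CC[G]e_\sigma$. Pull-back makes $H^1(X)$ a right $\CC[G]$-module, and we have $\bM$-equivariant isomorphisms
\[
H^1(A)_\sigma\simeq H^1(X)e_\sigma\simeq H^1(X)\otimes_{\CC[G]}V_\sigma\simeq\big(H^1(X)\otimes V_\sigma\big)^G .
\]
By Lemma \ref{lem:criterion}, the Weil classes are algebraic (resp. Hodge) if and only if all the $\delta(V_\sigma)$ are trivial on $\bM$ (resp. on $\bH$). In case (2) of the theorem, every irreducible constituent of $V_\sigma$ has a real character, because the field of values of this character is isomorphic to the centre of the simple factor. The three cases now follow from the three cases of Proposition \ref{prop:trivial}.
\end{proof}

\begin{remark}
For an \'etale covering, only Proposition \ref{prop:funct}, Proposition \ref{prop:schoen} and Brauer's theorem are needed. The cycles then come from the canonical systems of the intermediate curves $X/H$.
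\end{remark}

\section{The Hodge ring of the powers of $J$}\label{sec:hodge}

For an irreducible representation $V$ of $G$ we put $W_V:=(H^1(X)\otimes V)^G$, so that $H^1(X)=\bigoplus_VW_V\otimes V^\vee$. The intersection form identifies $W_{V^\vee}$ with the dual of $W_V$. It follows that
\[
\bL=\prod_{V\text{ orthogonal}}\Sp(W_V)\ \times\prod_{V\text{ symplectic}}\mathrm{O}(W_V)\ \times\prod_{\{V,V^\vee\},\ V\not\simeq V^\vee}\GL(W_V).
\]
We denote by $\det_V$ the determinant of the action of $\bL$ on $W_V$. The group $\bS$ is the common kernel of these characters. By property (a) of \S\ref{sec:prelim} we have $\Mot(J)\subset\bL$, and $\det_V$ pulls back to $\delta(V)$ on $\bM$.

\subsection{The Hodge conjecture}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
By hypothesis we have
\[
\bS\subset\Hg(J)\subset\Mot(J)\subset\bL .
\]
The characters $\det_V$ embed $\bL/\bS$ in a torus. A closed subgroup of a torus is the intersection of the kernels of the characters which vanish on it. So it suffices to show that a character $\prod_V\det_V^{n_V}$ which is trivial on $\Hg(J)$ is trivial on $\Mot(J)$. This is Proposition \ref{prop:trivial}, applied to the virtual representation $\sum_Vn_VV$. Hence $\Hg(J)=\Mot(J)$, and we conclude by property (c) of \S\ref{sec:prelim}.
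\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
We use the following result \cite[Theorem 1.3]{LLS}. Consider the family of all $G$-coverings of a given topological type, with base of genus $g$. Suppose that the coverings are \'etale and $g\geq2r+2$, or that $g>\max(2r+1,r^2)$. Then the identity component of the Zariski closure of the monodromy group acting on $H^1(X)$ is the commutator subgroup of $\bL$.

This commutator subgroup is the product of the groups $\Sp(W_V)$, $\SO(W_V)$ and $\SL(W_V)$, that is, $\bS$. At a very general point of the family, the Hodge group contains the connected monodromy group \cite{Andre}. So Theorem \ref{thm:hodge} applies. When $N$ is a prime power, its hypothesis on $F_N$ is a case of Aoki's theorem \cite{Aoki2} that the Hodge conjecture holds for abelian varieties of Fermat type of such a degree.
\end{proof}

\subsection{The general Hodge conjecture}

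The deduction of Theorem \ref{thm:ghc} from Theorem \ref{thm:hodge} follows the method of Hazama \cite{Hazama} and Abdulali \cite{Abdulali}.

\begin{proof}[Proof of Theorem \ref{thm:ghc}]
We first describe the representations of the Hodge group.

\paragraph{Step 1}
By Proposition \ref{prop:trivial} (1), all the $\det_V$ are trivial on $\Mot(J)$. Hence $\Hg(J)=\Mot(J)=\bS$, and this group is a product of groups $\Sp(W_V)$ and $\SL(W_V)$. It contains the image of the cocharacter $\mu$ which acts by $t^{p-q}$ on classes of type $(p,q)$. Since $\det_V\circ\mu$ is trivial, each $W_V$ has Hodge numbers of the form $(p_V,p_V)$.

Choose a Borel subgroup of $\bS$ which preserves $H^{1,0}(X)$. Every fundamental representation of $\bS$ is generated by a highest weight vector in $\bigwedge^kW_V^{1,0}$, for some $V$ and some $k\leq p_V$. For a factor $\SL(W_V)$ we use here both $W_V$ and its dual $W_{V^\vee}$. Taking tensor products of these vectors, we see that every irreducible representation of $\bS$ is isomorphic to one generated by a vector of type $(d,0)$ in $H^1(X)^{\otimes d}\subset H^d(X^d)$, for some $d$.

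\paragraph{Step 2}
Let $E\subset H^n(J^k,\QQ)$ be a Hodge substructure whose types $(p,q)$ satisfy $p,q\geq c$. Let $U$ be an irreducible $\bS$-submodule of $E\otimes\CC$, and let $d$ be as in Step 1. The weight $d$ of $\mu$ occurs in $U$. Hence $d\leq n-2c$ and $d\equiv n\pmod 2$.

As $\bS$ is reductive, there is an $\bS$-equivariant map $H^d(X^d)\to H^n(J^k)$ with image $U$. By Poincar\'e duality it is given by a class in $H^{d+n}(X^d\times J^k)$ which is fixed by $\bM$. This class is a linear combination of classes of subvarieties of codimension $(d+n)/2$. Their projections to $J^k$ have codimension at least $(d+n)/2-d\geq c$.

\paragraph{Conclusion}
The space $U$ is supported on the union of these projections. Since $E\otimes\CC$ is a finite sum of such submodules, $E$ is supported in codimension $c$.
\end{proof}

\subsection{Two examples}

Let $G=\PSL_2(\mathbb{F}_7)$ and let $X\to C$ be \'etale, with $C$ of genus $g\geq2$. The algebra $\QQ[G]$ has a factor $M_3(K)$ with $K=\QQ(\sqrt{-7})$. The corresponding representations of dimension $3$ are not induced from a proper subgroup. A primitive idempotent of this factor defines an abelian variety $A$ of dimension $6g-6$ with an action of $K$. Its Weil classes lie in $H^{6g-6}(A,\QQ)$, and they are algebraic by Theorem \ref{thm:weil}. Here $r=8$. So for $g\geq18$ and $C$ very general we have $\Hg(A)=\SL_{6g-6}$. The Picard number of $A$ is then $1$, and no nonzero Weil class is a polynomial in divisor classes. The group $G$ has no irreducible symplectic representation, so the general Hodge conjecture holds for all powers of $J$.

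Let now $G=\SL_2(\mathbb{F}_5)$. All its characters are real, so every $G$-covering has symmetric branching. Its faithful irreducible representations are symplectic, and they give abelian subvarieties of $J$ with an action of a totally definite quaternion algebra. By Theorem \ref{thm:weil}, the Weil classes attached to all subfields of these algebras are algebraic, for every $G$-covering of every curve.

\subsection{Outlooks}

Three questions are left open. First, cyclic coverings of $\PP^1$ realize every element of $\DD^0$ with nonnegative coefficients. So the hypothesis on Fermat curves in Theorem \ref{thm:weil} (3) cannot be removed for all coverings without proving it. Second, the genus bounds in Corollary \ref{cor:general} come only from \cite{LLS}, and any improvement of that theorem extends the corollary. Third, when $V$ is symplectic and $\dim W_V=2p$, one of the two summands of $\bigwedge^pW_V$ under $\SO(W_V)$ has no class of type $(p,0)$. Our method does not show that this summand is supported on a divisor, which is why such representations are excluded from Theorem \ref{thm:ghc}.

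\begin{thebibliography}{99}

\bibitem{Abdulali}
{\sc Abdulali, S.}
Abelian varieties and the general Hodge conjecture.
{\em Compositio Math. 109} (1997), 341--355.

\bibitem{ACV}
{\sc Abramovich, D., Corti, A., and Vistoli, A.}
Twisted bundles and admissible covers.
{\em Comm. Algebra 31} (2003), 3547--3618.

\bibitem{Andre}
{\sc Andr\'e, Y.}
Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part.
{\em Compositio Math. 82} (1992), 1--24.

\bibitem{AndreBook}
{\sc Andr\'e, Y.}
{\em Une introduction aux motifs}, vol.~17 of {\em Panoramas et Synth\`eses}.
Soci\'et\'e Math\'ematique de France, Paris, 2004.

\bibitem{Aoki1}
{\sc Aoki, N.}
Some new algebraic cycles on Fermat varieties.
{\em J. Math. Soc. Japan 39} (1987), 385--396.

\bibitem{Aoki2}
{\sc Aoki, N.}
Some remarks on the Hodge conjecture for abelian varieties of Fermat type.
{\em Comment. Math. Univ. St. Pauli 49} (2000), 177--194.

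\bibitem{Deligne}
{\sc Deligne, P.}
Les constantes des \'equations fonctionnelles des fonctions $L$.
In {\em Modular functions of one variable II}, vol.~349 of {\em Lecture Notes in Math.} Springer, Berlin, 1973, pp.~501--597.

\bibitem{vGV}
{\sc van Geemen, B., and Verra, A.}
Quaternionic Pryms and Hodge classes.
{\em Topology 42} (2003), 35--53.

\bibitem{Hazama}
{\sc Hazama, F.}
The generalized Hodge conjecture for stably nondegenerate abelian varieties.
{\em Compositio Math. 93} (1994), 129--137.

\bibitem{Jannsen}
{\sc Jannsen, U.}
Motives, numerical equivalence, and semi-simplicity.
{\em Invent. Math. 107} (1992), 447--452.

\bibitem{LLS}
{\sc Landesman, A., Litt, D., and Sawin, W.}
Big monodromy for higher Prym representations.
arXiv:2401.13906.

\bibitem{Laumon}
{\sc Laumon, G.}
Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil.
{\em Publ. Math. IH\'ES 65} (1987), 131--210.

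\bibitem{Lieberman}
{\sc Lieberman, D.}
Numerical and homological equivalence of algebraic cycles on Hodge manifolds.
{\em Amer. J. Math. 90} (1968), 366--374.

\bibitem{Markman}
{\sc Markman, E.}
Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds.
arXiv:2502.03415.

\bibitem{MZ}
{\sc Moonen, B., and Zarhin, Yu.}
Weil classes on abelian varieties.
{\em J. Reine Angew. Math. 496} (1998), 83--92.

\bibitem{PZ}
{\sc Patel, D., and Zhang, Y.}
Algebraicity of Hodge classes on some generalized Prym varieties.
Preprint, 2025.

\bibitem{ST}
{\sc Saito, T., and Terasoma, T.}
Determinant of period integrals.
{\em J. Amer. Math. Soc. 10} (1997), 865--937.

\bibitem{Schoen}
{\sc Schoen, C.}
Hodge classes on self-products of a variety with an automorphism.
{\em Compositio Math. 65} (1988), 3--32.

\bibitem{SchoenAdd}
{\sc Schoen, C.}
Addendum to: Hodge classes on self-products of a variety with an automorphism.
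{\em Compositio Math. 114} (1998), 329--336.

\bibitem{Serre}
{\sc Serre, J.-P.}
{\em Linear representations of finite groups}, vol.~42 of {\em Graduate Texts in Mathematics}.
Springer, New York, 1977.

\bibitem{Shioda}
{\sc Shioda, T.}
Algebraic cycles on abelian varieties of Fermat type.
{\em Math. Ann. 258} (1981), 65--80.

\bibitem{Weil}
{\sc Weil, A.}
Abelian varieties and the Hodge ring.
In {\em Collected papers}, vol.~III. Springer, New York, 1979, pp.~421--429.

\end{thebibliography}

\end{document}
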